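\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\T{\mathbb T}\def\pa{\partial}\def\na{\nabla}\def\de{\delta}
\def\ga{\gamma}\def\ka{\kappa}\def\la{\lambda}\def\om{\omega}
\def\ve{\varepsilon}\def\ls{\lesssim}\def\dv{\operatorname{div}}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cR{\mathcal R}
\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cI{\mathcal I}\def\sh{\mathsf h}\def\tX{\widetilde X}
\def\lb{[\![}\def\rb{]\!]}

\begin{document}

\title[3D Couette flow at critical regularity]
{Transition threshold for the 3D Couette flow in a finite channel at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the plane Couette flow $(y,0,0)$ in $\T\times[-1,1]\times\T$, with no-slip walls and small viscosity $\nu=Re^{-1}$. Chen, Wei and Zhang proved that it is stable under perturbations of size $c_0\nu$ in $H^2$. We prove that size $c_0\nu$ in the scaling-critical space $H^{1/2}$ is enough: the solution is global, stays close to the Couette flow, and converges to a streak at the rate $\nu^{1/3}$. As a consequence, for $0\le s<1/2$, every Leray--Hopf solution starting within $c\,\nu^{5/4-s/2}$ of the Couette flow in $H^s$ returns to it. In particular, the threshold exponent in the energy norm is at most $5/4$. The proof uses a passive scalar carried by the full velocity as the wall-normal coordinate, together with a resolvent estimate around rough streaks.
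\end{abstract}

\maketitle

\section{Introduction}

The plane Couette flow is linearly stable at every Reynolds number \cite{Rom}, yet small disturbances make it turbulent when $Re=\nu^{-1}$ is large. Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD} proposed to quantify this by the smallest amplitude that causes transition. In the formulation of Bedrossian, Germain and Masmoudi \cite{BGM1}, one fixes a norm $X$ and asks for the least exponent $\beta(X)$ such that perturbations with $\|u_0\|_X\ll\nu^{\beta}$ stay small and decay. Formal asymptotics can be found in \cite{Cha}.

In $\T\times\mathbb R\times\T$, Bedrossian, Germain and Masmoudi obtained $\beta\le1$ in Gevrey classes \cite{BGM2} and $\beta\le3/2$ in $H^{\sigma}$, $\sigma>9/2$ \cite{BGM1}. Wei and Zhang \cite{WZ} reached $\beta\le1$ in $H^2$. Chen, Wei and Zhang \cite{CWZ} proved the same bound in the no-slip channel, building on the two-dimensional work \cite{CLWZ}. The recent results for $\T\times\mathbb R^2$ \cite{CYY} and for the pipe \cite{CMWZ} also assume smallness in $H^2$.

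The original question concerns the energy norm, where much less is known. The early resolvent bounds \cite{KLH,LK} use stronger norms and give much larger exponents. In the other direction, Bian, Grenier, Iooss and Yang \cite{BGIY} recently reported a computer-assisted construction of steady states at $L^2$ distance of order $\nu^{1/2}$ from the Couette flow.

In this paper we lower the regularity in the theorem of \cite{CWZ} from $H^2$ to $H^{1/2}$, with no loss in the size of the data. Let $I=(-1,1)$, $\T=\mathbb R/2\pi\mathbb Z$ and $\Omega=\T\times I\times\T$. The perturbation $u=(u^1,u^2,u^3)$ solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tu-\nu\Delta u+y\pa_xu+u^2e_1+u\cdot\na u+\na p=0,\qquad \dv u=0,\\
&u|_{y=\pm1}=0,\qquad u|_{t=0}=u_0 .
\end{aligned}\right.
\end{equation}
Let $\mathcal A$ be the Stokes operator. For $0\le s\le1$ put $H^s_\sigma=D(\mathcal A^{s/2})=[L^2_\sigma,H^1_{0,\sigma}]_s$. Its norm is equivalent to the $H^s$ norm for $s\ne1/2$, and $H^{1/2}_\sigma$ is the space of Fujita and Kato \cite{FK}. We write $P_0$ for the average in $x$ and $u_{\neq}=u-P_0u$.

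\begin{Theorem}\label{thm1}
There exist $\nu_0,c_0,\epsilon,C>0$ such that the following holds. If $0<\nu\le\nu_0$ and
\[
\|u_0\|_{H^{1/2}_\sigma}\le c_0\nu,
\]
then the Fujita--Kato solution of \eqref{NS} is global and smooth for $t>0$. For $t\ge1$ it satisfies:
\begin{itemize}
\item Uniform bounds and decay:
\begin{gather}
\|u(t)\|_{L^\infty}\le C\nu^{-1}e^{-\nu t/2}\|u_0\|_{H^{1/2}_\sigma},\label{m1}\\
\frac{\|u^1(t)\|_{L^2}}{\min(t,\nu^{-1})}+\|(u^2,u^3)(t)\|_{L^2}\le \frac{Ce^{-\nu t/2}}{\min(\nu t,1)^{1/4}}\|u_0\|_{H^{1/2}_\sigma}.\label{m2}
\end{gather}
\item Convergence to a streak:
\begin{equation}\label{m3}
\|u_{\neq}(t)\|_{L^2}\le C\nu^{-1/2}e^{-\epsilon\nu^{1/3}t}\|u_0\|_{H^{1/2}_\sigma}.
\end{equation}
\end{itemize}
\end{Theorem}

Below $H^{1/2}$ we consider Leray--Hopf solutions. By this we mean weak solutions that satisfy the energy inequality from time $0$ and from almost every later time.

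\begin{Theorem}\label{thm2}
Let $0\le s<1/2$. There exists $c_s>0$ such that, if $0<\nu\le\nu_0$ and
\[
\|u_0\|_{H^s_\sigma}\le c_s\,\nu^{\frac54-\frac s2},
\]
then every Leray--Hopf solution of \eqref{NS} is smooth for $t\ge1$. For $t\ge2$ it satisfies \eqref{m1}--\eqref{m3} with $\|u_0\|_{H^{1/2}_\sigma}$ replaced by $C_s\nu^{\frac s2-\frac14}\|u_0\|_{H^s_\sigma}$.
\end{Theorem}

Thus $\beta(H^s)\le\max(1,\frac54-\frac s2)$ for every $s\ge0$. Some remarks are in order.

\begin{itemize}
\item[1.] The power of $\nu$ in Theorem \ref{thm1} is optimal for closeness to the Couette flow. Indeed, the $x$-independent solutions have the form $(v^1,\nu v^2,\nu v^3)(\nu t,y,z)$, where $v$ solves a system that does not contain $\nu$. So smooth data of size $\nu$ can grow to size one; see for instance \cite[\S4.3]{BGIY}. Hence $\beta(H^s)=1$ for all $s\ge1/2$.

\item[2.] The index $1/2$ is critical for the Navier--Stokes scaling. For $s<1/2$, every ball of $H^s$ contains rescaled copies of arbitrarily large data. This is why Theorem \ref{thm2} concerns weak solutions.

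\item[3.] Theorem \ref{thm2} places the energy threshold exponent in $[1,5/4]$. If one asks only for relaminarization, the known lower bound is the exponent $1/2$ of \cite{BGIY}. In either sense, transition needs kinetic energy at least $c\,Re^{-5/2}$. So the law $Re^{-2.7}$, fitted in \cite{DMBH} at moderate $Re$, cannot be the asymptotic law in $\Omega$.

\item[4.] The quantity $\nu^{5/4-s/2}$ is the $H^s$ norm of an eddy of diameter $\nu^{1/2}$ and speed $\nu^{1/2}$, for which shear, viscosity and nonlinearity balance. We expect it to be the true threshold for $s<1/2$, but we do not prove this. We have not optimized the power of $\nu$ in \eqref{m3}. For $H^2$ data, \cite{CWZ} also gives bounds in higher norms, which we do not reproduce.
\end{itemize}

Besides the classical theory of the Stokes and Navier--Stokes equations \cite{FK,Soh}, we use three published results: Romanov's theorem \cite{Rom}, Wei's form of the Gearhart--Pr\"uss theorem \cite{Wei}, and one ODE estimate from \cite{CWZ}, stated as Lemma \ref{lem:Airy}.

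\medskip
\noindent{\bf Notations.} Constants in $\ls$ do not depend on $\nu$, on time, or on frequencies. $\|\cdot\|$ is the $L^2$ norm on $\Omega$, $I\times\T$ or $I$. The subscript $h$ refers to the directions $(x,z)$, and a prime is a wall-normal derivative. The variables dual to $(x,z)$ are $(k,l)$. We write $f_k$ for the Fourier coefficient in $x$. On Fourier coefficients, $\pa_x$ and $\pa_z$ act as $ik$ and $il$, also inside $\na$. We put
\begin{gather*}
m=(k^2+l^2)^{1/2},\qquad \de=(\nu/|k|)^{1/3},\qquad \ga=\nu\de^{-2},\\
R=\max(m,\de^{-1}),\qquad \mu=\min(m,\de^{-1}),
\end{gather*}
with $\de=1$ if $k=0$, and $m=1$ if $k=l=0$. For $k\neq0$ we have $\ga=|k|\de\ge\nu^{1/3}$. Functions of $m$ also denote Fourier multipliers, and $Q$ is the multiplier $m$.

\section{Key ideas and ingredients of the proof}

\subsection{Two difficulties}
At a time $t\le\nu^{-1}$, viscosity has smoothed the data only up to the length $\ell=(\nu t)^{1/2}$. The streak produced by lift-up then has $H^j$ norm of order $c_0\ell^{5/2-j}$. The linear theory of \cite{WZ,CWZ} requires the streak to be small in $H^4$, and this fails for $t\ll\nu^{-1}$. Sections 3 and 4 give a resolvent estimate that needs only the bounds available for $j\le3$.

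The second difficulty is that lift-up also acts on nonzero modes $k$ until they are dissipated. The resulting $x$-dependent streaks are as large as the mean streak, and their action on higher modes is too strong to be treated as a forcing. We therefore straighten the whole streak, and not only its average.

Coordinates adapted to the mean streak are used in \cite{BGM1,BGM2,WZ}, and coordinates following the mean crossflow in \cite{CMWZ}. Our coordinate is one component of Constantin's diffusive Lagrangian label \cite{Con}. The unknown $U^2$ below is the analogue of the good unknown $u^2+\ka u^3$ of \cite{WZ}.

\subsection{Reformulation of the perturbation system}
Let $v=u+ye_1$ be a smooth solution on $[0,T]$. Define $V$ by
\[
(\pa_t+v\cdot\na-\nu\Delta)V=0,\qquad V|_{y=\pm1}=\pm1,\qquad V|_{t=0}=y .
\]
As long as $|\na V-e_2|\le1/2$, we use $(x,Y,z)$ with $Y=V$ as coordinates, and write $y=Y+\eta(t,x,Y,z)$. From now on, derivatives refer to these coordinates. Put $D=\pa_t+Y\pa_x$, $J=1+\pa_Y\eta$, and
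\begin{gather*}
w=v-Ve_1=u+\eta e_1,\qquad U=Pw:=(Jw^1,\ w^2-w_h\cdot\na_h\eta,\ Jw^3),\\
a_*=J^{-2}(1+|\na_h\eta|^2)-1,\qquad b_*=-2J^{-1}\na_h\eta,\qquad B_*=J^{-1}PP^{T}-{\rm Id},\\
\Delta_\eta=\Delta+a_*\pa_Y^2+b_*\cdot\na_h\pa_Y .
\end{gather*}

\begin{Lemma}\label{lem:sys}
We have $U=0$ and $\eta=0$ on the walls, $(U,\eta)|_{t=0}=(u_0,0)$, and
\begin{equation}\label{sys}
(D-\nu\Delta_\eta)U+({\rm Id}+B_*)\na p=N,\qquad (D-\nu\Delta_\eta)\eta=U^2,\qquad \dv U=\pa_x\eta .
\end{equation}
Here $N$ is a sum of smooth functions of $\na\eta$ times components of
\begin{equation}\label{N}
U\,\na_hU,\qquad \na^2\eta\,U\,U,\qquad \nu\na^2\eta\,\na U,\qquad \nu\na^2\eta\,\na^2\eta\,U .
\end{equation}
\end{Lemma}

\begin{proof}
The old operator $\pa_t+v\cdot\na-\nu\Delta$ annihilates $V$, so it becomes $\mathcal D=D+w_h\cdot\na_h-\nu\Delta_\eta$. The old gradient becomes $J^{-1}P^T\na$. Hence $\mathcal Dw+J^{-1}P^T\na p=0$. Also $\mathcal D\eta=\mathcal Dy=w^2$, which is the second equation. The Piola identity gives $\dv(Pv)=0$, and $Pv=U+Y(J,-\pa_x\eta,0)$. This is the third equation. It can be rewritten as
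\[
\pa_Yw^2-\pa_Yw_h\cdot\na_h\eta-\pa_x\eta=-J\dv_hw_h .
\]
Differentiating $\mathcal D\eta=w^2$ and using this identity, we get
\begin{align*}
\mathcal D\pa_j\eta&=\pa_jw^2-\pa_jw_h\cdot\na_h\eta+\nu[\pa_j,\Delta_\eta]\eta\qquad(j=x,z),\\
\mathcal D\pa_Y\eta&=-J\dv_hw_h+\nu[\pa_Y,\Delta_\eta]\eta .
\end{align*}
The first equation now follows from the product rule for $\mathcal D(Pw)$.
\end{proof}

The point of \eqref{sys} is that the terms $u^2\pa_yu$ and $\eta\,\pa_xu$ have disappeared.

\subsection{Energy functionals}
Let $T_0=2\nu^{-1/3}$ and
\[
\ell(t)=\min(1,\nu t)^{1/2},\qquad M(t)=\ell^{1/2}e^{\nu t/2},\qquad K(t)=\frac{e^{-\epsilon\nu^{1/3}t}}{(\nu t)^{1/2}(1+t)} .
\]
Here $K(t)$ is the largest streamwise frequency that survives until time $t$. We have
\begin{equation}\label{K}
\ell K\le1,\qquad \ell^3K\le\nu,\qquad K\gtrsim1\ \text{ on }(0,T_0].
\end{equation}
For a sequence put $\|\alpha\|_K=\|(1+|k|/K)\alpha_k\|_{\ell^2}$. For a function put $\|f\|_{K,X}=\|(\|f_k\|_X)_k\|_K$, and omit $X$ when $X=L^2$. Thus $\|f\|_K\approx\|f\|+K^{-1}\|\pa_xf\|$.

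For one mode $k$ of $\Psi=(U,\eta,p)$, let $Z=(QU,k\eta)$ and
\begin{align*}
n(\Psi)={}&\nu^{1/2}\big(\|\na Z\|+\|R^{-1}\na^2Z\|\big)\\
&+\inf_{\na p=\pi_1+\pi_2}\big(\nu^{-1/2}\|QR^{-1}\pi_1\|+|k|^{-1/2}\|Q^{1/2}\na\pi_2\|\big),
\end{align*}
where $\pi_2=0$ if $k=0$. With $\Theta=1+(R\ell)^{-1/4}$, let
\[
X_k=\|\Theta QU_k\|,\qquad \tX_k=n(\Psi_k)+\nu^{1/2}\|\Theta\na QU_k\| .
\]
For $\tau\in2^{\mathbb Z}$ let $\cI_\tau=[\tau,2\tau]\cap[0,T]$, and put $\lb\phi\rb=\sup_\tau\|\phi\|_{L^2(\cI_\tau)}$. Our functionals are
\begin{align*}
E_1&=\sup_{0<t\le T}M\big(\ell^{-2}\|\na\eta\|_K+\|\eta\|_{K,H^3}\big)+\nu^{1/2}\lb M\|\eta\|_{K,H^4}\rb,\\
E_2&=\sup_{0<t\le T}M\|X\|_K+\lb M\|\tX\|_K\rb .
\end{align*}
We will prove that, as long as $E_1+\nu^{-1}E_2$ is small,
\begin{equation}\label{goal}
E_1\ls\nu^{-1}E_2,\qquad E_2\ls\|u_0\|_{H^{1/2}_\sigma}+\nu^{-1}E_2^2+E_1E_2+\nu E_1^2 .
\end{equation}

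\section{Resolvent estimates for the Couette flow}

In this section and the next, $k\ge1$ and $-\epsilon_1\de\le{\rm Im}\,c\le0$, where $\epsilon_1$ is a small absolute constant. We set
\[
L=i(Y-c)-\de^3(\pa_Y^2-m^2),\qquad \rho=|Y-{\rm Re}\,c|+\de,\qquad \chi=\big(i(Y-{\rm Re}\,c)+\de\big)^{-1}.
\]
Here $m$ is fixed and functions are defined on $I$. We write $L^{-1}$ for the inverse with Dirichlet conditions.

\subsection{Scalar estimates}

\begin{Lemma}\label{lem:sc}
Let $m\ge0$ and $v\in H^2(I)$.
\begin{itemize}
\item[(a)] If $v(\pm1)=0$ or $v'(\pm1)=0$, then $\|\rho v\|+\de^2\|\na v\|+\de^3\|\na^2v\|\ls\|Lv\|$.
\item[(b)] If $m\de\le1$, then $\|v\|+\de^3\|v''/\rho\|\ls\|Lv/\rho\|+\de^{1/2}\max|v(\pm1)|$.
\item[(c)] If $m\de\le1$ and $v=L^{-1}(g_1+g_2)$, then
\[
\de\|v\|+\de^2\|\na v\|+\de^3\|\na^2v\|\ls\|g_1\|+\de^{1/2}\|g_2\|_{L^\infty}+\de\|g_2'\| .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
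Part (a) is proved as in \cite{CLWZ,CWZ}. For real $c$, pairing $Lv$ with $v$ and with $(Y-c)v$ gives
\[
\de^3\|\na v\|^2\le\|Lv\|\|v\|,\qquad \|(Y-c)v\|^2\le\|Lv\|\|(Y-c)v\|+\de^3\|v'\|\|v\| .
\]
Combine these with $\de\|v\|\ls\|(Y-c)v\|+\de^2\|v'\|$ and with the equation. The imaginary part of $c$ is then absorbed.

If $v(\pm1)=0$, the bound for $\|v\|$ in (b) is the transpose of (a), and the equation bounds $v''$. In general, first subtract $v(\pm1)$ times bump functions of width $\de$.

For (c), let $\tilde g$ be $g_2$ mollified at scale $\de$ and cut off within $\de$ of the walls. Then $|\pa_Y^j(\chi\tilde g)|\ls\de^{-j}\rho^{-1}\|g_2\|_{L^\infty}$, and $\|L(\chi\tilde g)-g_2\|\ls\de^{1/2}\|g_2\|_{L^\infty}+\de\|g_2'\|$. Apply (a) to $v-\chi\tilde g$.
\end{proof}

The next lemma is part of \cite[Proposition 5.1]{CWZ}, in the numbering of the arXiv version.

\begin{Lemma}\label{lem:Airy}
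Let $\epsilon_1$ and $\de$ be small enough. There are solutions $\om_\pm=W_\pm''-m^2W_\pm$ of $L\om_\pm=0$ such that $W_\pm$ vanishes at both walls, $W_\pm'(\pm1)=1$, $W_\pm'(\mp1)=0$, and
\[
\|(1-|Y|)^\theta\om_\pm\|_{L^1}\le C_\theta\,\de^\theta\qquad(\theta\ge0).
\]
\end{Lemma}

\subsection{Spaces for the force and the pressure}
Let $Y_0$ be the point of $[-1,1]$ closest to ${\rm Re}\,c$, and put
\[
d=\de+1-|Y_0|,\qquad d_*=\min(d,\mu^{-1})\ge\de,\qquad \varpi=\mu d_*=\min(1,md).
\]
If $d>2\de$, then $Y_0={\rm Re}\,c$ is at distance more than $d/2$ from the walls. Fix $1\le\la\le\de^{-1}$ and define
\begin{align*}
|f|_{\cR}&=\de^{-1/2}\mu\|(1+d_*/\rho)f\|,\\
|f|_{S_\theta}&=m^{1/2}\|\na f\|+\varpi\big(\theta^{1/2}\|f'\|+(m+\theta)^{-1/2}\|f''\|\big),\qquad\theta\in\{0,\la\},\\
|f|_{\cG}&=\inf_{f=f_1+f_2}\big(\de^{-1/2}\mu\|f_1\|+m^{1/2}\|\na f_2\|\big).
\end{align*}
Let $|\cdot|_\cF$ be the norm of the sum space $\cF=\cR+S_0+S_\la$. If $m\de\ge1$, the norms of $\cR$, $\cF$ and $\cG$ are all comparable to $\de^{-3/2}\|\cdot\|$. In general,
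\begin{equation}\label{emb}
|f|_\cG\ls|f|_\cF,\qquad |f|_\cR\ls\de^{-3/2}\|f\|,\qquad |f|_\cF\ls\de^{-1/2}\|\na f\| .
\end{equation}
For the last bound with $m\de<1$, put $f(Y_0)e^{-m^2(Y-Y_0)^2}$ in $S_0$. The remainder vanishes at $Y_0$ and is bounded in $\cR$ by Hardy's inequality. Lemma \ref{lem:sc}(a) and (c) give, for $v\in H^2\cap H^1_0$,
\begin{equation}\label{scG}
m\big(\de^{1/2}\|v\|+\de^{3/2}\|\na v\|+\de^{3/2}R^{-1}\|\na^2v\|\big)\ls|Lv|_\cG .
\end{equation}

\subsection{The pressure estimate}
The following proposition says that the pressure gradient lies in the same space as the force.

\begin{Proposition}\label{prop:C}
Let $W\in H^3\cap H^2_0(I)$ and $p\in H^1(I)$ solve
\begin{equation}\label{C}
LW'-iW+m^2p=m\phi,\qquad LW+p'=\psi .
\end{equation}
Then
\[
|\na p|_\cF+\frac{\de^3}m|W'''|_\cR+\de^{1/2}\|W'\|+\de^{3/2}\big(\|\na W'\|+R^{-1}\|\na^2W'\|\big)\ls|\phi|_\cF+|\psi|_\cF .
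\]
\end{Proposition}

\begin{proof}
Normalize the right side to $1$, and let $\om=W''-m^2W$. From \eqref{C},
\begin{equation}\label{C2}
L\om=m\phi'-m^2\psi,\qquad (p'-\psi)'=m^2p-m\phi-2iW,
\end{equation}
and $p'-\psi=\de^3W''$ at the walls. If $\om_0$ is any solution of the first equation, the boundary conditions for $W$ give
\begin{equation}\label{dec}
\om=\om_0+\sum_\pm c_\pm\om_\pm,\qquad |c_\pm|=\Big|\int_I\om_0\frac{\sinh(m(1\pm Y))}{\sinh 2m}\,dY\Big| .
\end{equation}

{\bf Step 1.} A bound for $W$ when $m\de\ge1$.
Take $\om_0\in H^1_0$. The energy estimate gives $\de^3\|\na\om_0\|\ls m\de^{3/2}$, so $\|\om_0\|\ls\de^{-3/2}$. Also $|c_\pm|\ls m^{-1/2}\|\om_0\|$, and $\|\na W_\pm\|\ls m^{-1/2}\|\om_\pm\|_{L^1}\ls m^{-1/2}$. Hence
\begin{equation}\label{Whi}
m\|\na W\|\ls\de^{-3/2}.
\end{equation}

{\bf Step 2.} A particular solution when $m\de<1$.
By the definition of $\cF$, we can write $m\phi'-m^2\psi=F+\Phi_0'+g_2$ with
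\[
\|(1+d_*/\rho)\Phi_0\|+m^{-1}\|g_2\|\ls\de^{1/2}.
\]
Here $F$ is a sum of three terms, coming from the two smooth parts of $\phi$ and the smooth part of $\psi$. Each satisfies
\begin{equation}\label{F}
\|F\|\ls m^{1/2},\qquad d_*\big(\|F\|^{1/2}\|F'\|^{1/2}+\|F\|_{L^\infty}+\de^{1/2}\|F'\|\big)\ls1 .
\end{equation}
By linearity we treat them as one term. We have $F=L(\chi F)+\de^3(\chi F)''+g_1$ with $|g_1|\ls\de|\chi F|$. By \eqref{F}, $\|\chi F\|+\de\|(\chi F)'\|\ls\de^{-1/2}d_*^{-1}$. So $\Phi=\Phi_0+\de^3(\chi F)'$ and $g_1$ satisfy
\[
\|(1+d_*/\rho)\Phi\|+\|(d_*+\rho)g_1\|\ls\de^{1/2}.
\]
Let $v=L^{-1}\Phi$, $v_1=L^{-1}(iv+g_1)$ and $v_2=L^{-1}g_2$. Since $L(v')=\Phi'-iv$, we may take
\[
\om_0=\chi F+v'+v_1+v_2 .
\]
Apply Lemma \ref{lem:sc}(a) to $v$, $v_1$, $(Y-{\rm Re}\,c)v_1$ and $v_2$, and apply (b) to $v$. This gives
\begin{gather*}
\|(d_*+\rho)v\|+\de^2\|v'\|+\de^3\|(1+d_*/\rho)v''\|\ls\de^{1/2},\\
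\|(d_*+\rho)\rho v_1\|+d_*\de^2\|v_1'\|+m^{-1}\big(\|\rho v_2\|+\de^2\|v_2'\|\big)\ls\de^{1/2}.
\end{gather*}
With $\sigma=\min(d_*+\rho,m^{-1})\ge d_*$, it follows that
\begin{gather}
\|v\|_{L^1}+d_*^{1/2}\|v\|+\|\sigma(v_1+v_2)\|_{L^1}\ls1,\label{v}\\
\de^2\|\om_0\|+\de^3\|(1+d_*/\rho)\om_0'\|\ls\de^{1/2}.\label{om0}
\end{gather}
In \eqref{dec}, integrate the term $v'$ by parts and use $\|\chi F\|_{L^1}\ls(m/\de)^{1/2}$. We get $|c_\pm|\ls(d_*\de)^{-1/2}$.

{\bf Step 3.} A bound for $W$ when $m\de<1$.
Let $h\in H^1_0$ satisfy $|h|\ls\sigma$ and $\|h'\|\ls m^{-1/2}$. Assume also that $\|h'\|_{L^\infty}\ls1$ or $\|h'\|\ls d_*^{1/2}$. We claim that $|\int\om h|\ls1$.

The terms $v'$, $v_1$ and $v_2$ are handled by \eqref{v}. Since $|h|\ls(1-|Y|)+d_*^{1/2}(1-|Y|)^{1/2}$, Lemma \ref{lem:Airy} gives $|\int\om_\pm h|\ls(d_*\de)^{1/2}$. It remains to treat $\chi F$.

If $d\le2\de$, then $1-|Y|\le\rho$, and Hardy's inequality gives $|\int\chi Fh|\ls\|F\|\|h'\|\ls1$. If $d>2\de$, let $\zeta$ be a smooth bump equal to $1$ for $|Y-Y_0|\le d_*/4$ and to $0$ for $|Y-Y_0|\ge d_*/2$. We have $|h(Y_0)|\ls d_*$, and Hardy's inequality at $Y_0$ handles $h-h(Y_0)\zeta$. Finally, $\chi$ has a bounded Fourier transform, so
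\[
\Big|\int\chi F\zeta\Big|\ls\|F\zeta\|^{1/2}\|(F\zeta)'\|^{1/2}\ls d_*^{-1}.
\]
This proves the claim.

Note that $\min(1-|Y|,m^{-1})\ls\sigma$. So the claim applies to the Dirichlet Green function of $m^2-\pa_Y^2$, to $(m^2-\pa_Y^2)^{-1}g$ with $\|g\|=m^{1/2}$, and to every $h\in H^1_0$ with $\|\na h\|=d_*^{1/2}$. By duality,
\begin{equation}\label{Wlo}
\|W\|_{L^\infty}+m^{1/2}\|W\|+d_*^{1/2}\|W'\|\ls1 .
\end{equation}

{\bf Step 4.} Unweighted bounds, for all $m$.
Let $A=\de^{3/2}R^{-1}\|\na^2W'\|$. Write $p=p_1+p_2$, where $p_1$ solves the second equation of \eqref{C2} with $p_1'=\psi$ at the walls. We use the $H^1$ estimate for this Neumann problem on the rough parts of $\phi,\psi$, and the $H^2$ estimate on the rest. This gives $|\na p_1|_\cG\ls1+m^{1/2}\|W\|\ls1$.

The function $p_2$ solves $p_2''=m^2p_2$, with $p_2'=\de^3W''$ at the walls. By \eqref{Whi} and \eqref{Wlo}, $\|W'\|\ls\de^{-1/2}\mu/m$. Hence
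\[
|\na p_2|_\cG\ls\frac{\mu^{3/2}\de^3}{m^{1/2}}\|W''\|_{L^\infty}\ls\frac{\mu^{3/2}\de^3}{m^{1/2}}\|W'\|^{1/4}\|\na^2W'\|^{3/4}\ls A^{3/4}.
\]
On the other hand, $W'/m=L^{-1}(\phi-mp+iW/m)$. Use \eqref{scG} for $\phi-mp$. For $W/m$, use Lemma \ref{lem:sc}(c) and \eqref{Wlo} if $m\de<1$, and Lemma \ref{lem:sc}(a) and \eqref{Whi} otherwise. We find $A\ls1+A^{3/4}$. Therefore
\begin{equation}\label{unw}
|\na p|_\cG+\de^{1/2}\|W'\|+\de^{3/2}\|\na W'\|+A\ls1 .
\end{equation}
This finishes the proof when $m\de\ge1$.

{\bf Step 5.} The remaining bounds when $m\de<1$.
If $d\le2\de$, the bound for $|W'''|_\cR$ is contained in \eqref{unw}. Otherwise let $\om_b=\om-\om_0$. Then $L\om_b=0$ and $\de^2\|\om_b\|+\de^3\|\om_b'\|\ls\de^{1/2}$. Lemma \ref{lem:sc}(a) gives
\[
\de^2\|(\zeta\om_b)'\|\ls\de^3\big(d_*^{-1}\|\om_b'\|+d_*^{-2}\|\om_b\|\big)\ls\de^{1/2}d_*^{-1}.
\]
Thus $\de^3\|(1+d_*/\rho)\om_b'\|\ls\de^{1/2}$. Since $W'''=\om_0'+\om_b'+m^2W'$, the bound for $|W'''|_\cR$ follows from \eqref{om0} and \eqref{Wlo}.

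Finally let $\xi=(mp,p'-\psi)$. By \eqref{C2}, \eqref{Wlo} and \eqref{unw}, we have $\|\xi\|\ls m^{-3/2}$ and $\xi'+m\xi=q_1+q_2$, where
\[
\de^{-1/2}\|q_1\|+m^{1/2}\|q_2\|+d_*^{1/2}\|q_2'\|\ls1 .
\]
Put $\xi_1=\int_{-1}^Ye^{-m(Y-s)}q_1(s)\,ds$. Then $\|\na\xi_1\|\ls\de^{1/2}$, so $|\xi_1|_\cF\ls1$ by \eqref{emb}. The function $\xi_2=\xi-\xi_1$ satisfies $\|\na\xi_2\|\ls m^{-1/2}$ and $\|\xi_2''\|\ls d_*^{-1/2}$, so $|\xi_2|_{S_0}\ls1$. Hence $|\na p|_\cF\ls1$.
\end{proof}

\section{Resolvent estimates around a rough streak}

Now functions depend on $(Y,z)$, and $\|\cdot\|_\cF$, $\|\cdot\|_\cG$, $\|\cdot\|_\cR$ are the $\ell^2$ sums over $l$ of the norms above. Let $b=(a,B)$ consist of a real function and a real matrix with
\begin{equation}\label{b}
\|b\|_{H^j(I\times\T)}\le\ve_0\la^{j-3/2},\qquad j=0,1,2,
\end{equation}
for some $1\le\la\le\de^{-1}$. By interpolation,
\begin{equation}\label{b2}
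\la^{1/2}\|b\|_{L^\infty}+\|\na b\|_{L^\infty_YL^2_z}+\|\na b\|_{H^{1/2}}\ls\ve_0 .
\end{equation}

\subsection{Multiplier estimates}
Call a weight ${\sf w}(m)>0$ \emph{admissible} if ${\sf w}(m)/{\sf w}(\tilde m)\le\max(m/\tilde m,\tilde m/m)$ for all $m,\tilde m$. The weights $m^{\pm1}$, $m^{1/2}$, $\mu$, $\mu/m$, $\varpi$, $\varpi/m$ and $\varpi(m+\la)^{-1/2}$ are admissible.

\begin{Lemma}\label{lem:mult}
For functions of $z$ and admissible ${\sf w}$, we have $\|{\sf w}(\beta f)\|\ls\|\beta\|_{H^1}\|{\sf w}f\|$. If ${\sf w}/m$ is also admissible, then $\|{\sf w}Q^{-1}(f\pa_z\beta)\|\ls\|\beta\|_{H^1}\|{\sf w}f\|$. Under \eqref{b}, $\|bf\|_\cF\ls\ve_0\|f\|_\cF$.
\end{Lemma}

\begin{proof}
The kernel of ${\sf w}\beta{\sf w}^{-1}$ is at most $|\hat\beta(l-\tilde l)|\big(1+|l-\tilde l|(m^{-1}+\tilde m^{-1})\big)$. This is the sum of an $\ell^1$ convolution kernel and a Hilbert--Schmidt kernel. The second bound follows from $f\pa_z\beta=\pa_z(\beta f)-\beta\pa_zf$.

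The first bound, applied at each $Y$, shows that $b$ acts on $\cR$ with norm $O(\ve_0)$. Now let $f$ have norm $1$ in $S_0$ or $S_\la$. Then $\|f\|_{L^\infty}\ls k^{-1/2}\|Qf\|_{L^\infty_YL^2_z}\ls k^{-1/2}$. We obtain
\begin{align*}
\|Q^{1/2}\na(bf)\|&\ls\ve_0\|Q^{1/2}\na f\|+\|\na b\|_{H^{1/2}}\|Qf\|_{L^\infty_YL^2_z}\ls\ve_0,\\
\la^{1/2}\|(bf)'\|&\le\la^{1/2}\big(\|b\|_{L^\infty}\|f'\|+\|b'\|\|f\|_{L^\infty}\big)\ls\ve_0,\\
\|\varpi(Q+\la)^{-1/2}(bf)''\|&\ls\ve_0+\la^{-1/2}\big(\|b''\|\|f\|_{L^\infty}+\|b'\|_{L^\infty_YL^4_z}\|f'\|_{L^2_YL^4_z}\big)\ls\ve_0 .
\end{align*}
So $bf$ has norm $O(\ve_0)$ in $S_\la$.
\end{proof}

We also use the elementary bounds
\begin{equation}\label{sob}
\|f\|_{L^\infty_z}\ls|k|^{-1/2}\|Qf\|_{L^2_z},\qquad \|Q^{-1}f\|_{L^2_z}\ls|k|^{-1/2}\|f\|_{L^1_z}.
\end{equation}

\subsection{The full linearized system}
Let $L_a=L-\de^3a\pa_Y^2$.

\begin{Proposition}\label{prop:res}
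Assume \eqref{b} with $\ve_0$ small. Let $U,\eta\in H^2\cap H^1_0$ and $p\in H^1$ solve
\begin{equation}\label{res}
L_aU+({\rm Id}+B)\na p=f,\qquad L_a(k\eta)-U^2=g,\qquad \dv U=ik\eta .
\end{equation}
Then, with $Z=(QU,k\eta)$,
\[
\de^{1/2}\|Z\|+\de^{3/2}\big(\|\na Z\|+\|R^{-1}\na^2Z\|\big)+\|\na p\|_\cG+\|LU\|_\cG\ls\|f\|_\cF+\|Q^{-1}g\|_\cF .
\]
\end{Proposition}

One term in the proof is not a small perturbation: it comes from the dependence of the viscous coefficient on $z$. As in \cite{WZ,CWZ}, we remove it by subtracting a singular part from $U^2$. Here the singular part is explicit.

\begin{proof}
Let $A_0$ be the right side, and $A=A_0+\|\na p\|_\cF$. By Lemma \ref{lem:mult}, $\|L_aU\|_\cF\ls A$. Apply \eqref{scG}, and absorb $\de^3aU''$ by Lemma \ref{lem:mult}. This gives
\begin{equation}\label{U}
\de^{1/2}\|QU\|+\de^{3/2}\big(\|\na QU\|+\|R^{-1}\na^2QU\|\big)+\|LU\|_\cG\ls A .
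\end{equation}
Let $W=U^2$. The horizontal divergence of the first equation gives
\begin{equation}\label{EW}
\begin{aligned}
L_aW'-iW+Q^2p&=ig-\dv_h(f-B\na p)_h-\Sigma,\qquad \Sigma=\de^3\pa_za\,\pa_Y^2U^3,\\
L_aW+p'&=(f-B\na p)\cdot e_2 .
\end{aligned}
\end{equation}
Also $W=W'=0$ at the walls. Lemma \ref{lem:mult} and \eqref{U} give
\begin{equation}\label{Sw}
\de^{-1/2}\|\mu Q^{-1}\Sigma\|\ls\ve_0A .
\end{equation}
If $d\le2\de$, this bounds $\|Q^{-1}\Sigma\|_\cR$, and we go directly to Step 3 with $W_s=0$. In Steps 1 and 2 we assume $d>2\de$.

{\bf Step 1.} The profile of $U^3$.
Put $\alpha(z)=1+a(Y_0,z)$ and $\beta=a-a(Y_0,\cdot)$. By \eqref{b2}, $\|\beta\|_{L^2_z}\ls\ve_0\rho$. Define
\[
\sh(Y,z)=\int_0^\infty\exp\big(-is(Y-c)-\alpha\de^3s^3/3\big)\,ds .
\]
Integration by parts in $s$ gives
\begin{equation}\label{h}
i(Y-c)\sh-\alpha\de^3\sh''=1,\qquad \|\pa_Y^j\sh\|_{H^1_z}\le C_j\rho^{-1-j}.
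\end{equation}
Write $L_aU^3=q+q_r$ with $\|q_r\|_\cR\ls A$, where $q\in S_0+S_\la$ contains only modes with $m\de<1$. Then
\[
\|Qq\|_{L^\infty_YL^2_z}+\|\varpi q'\|_{L^\infty_YL^2_z}+\de^{1/2}\|\varpi q''\|\ls A .
\]
The function $v=U^3-q\sh$ solves
\[
i(Y-c)v-\de^3(1+a)v''=q_r-\de^3Q^2U^3+\de^3\beta q\sh''+\de^3(1+a)(2q'\sh'+q''\sh).
\]
Each term $G$ on the right satisfies $\|\varpi G/\rho\|\ls\de^{1/2}A$. This follows from \eqref{U}, \eqref{h}, Lemma \ref{lem:mult} and $\de^3\|\rho^{-3}\|\ls\de^{1/2}$. At the walls $\rho\ge d$, so $\|\varpi v(\pm1,\cdot)\|\ls\|Qq(\pm1,\cdot)\|\ls A$. Apply Lemma \ref{lem:sc}(b) with $m=0$, and absorb $\de^3av''$. We get $\de^3\|\varpi v''/\rho\|\ls\de^{1/2}A$.

Let $q_0=q(Y_0,\cdot)$. Since $\|\varpi(q-q_0)\|_{L^2_z}\ls\rho A$, we deduce
\[
\de^3\|\varpi(\pa_Y^2U^3-q_0\sh'')/\rho\|\ls\de^{1/2}A .
\]
Put $\vartheta=q_0\pa_z\alpha$, so that $\|\vartheta\|_{L^2_z}\ls\ve_0A$. Then
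\[
\Sigma-\de^3\vartheta\sh''=\de^3\pa_za\,(\pa_Y^2U^3-q_0\sh'')+\de^3q_0\sh''\pa_z\beta .
\]
We bound the first term by Lemma \ref{lem:mult}. For the second we use $\|Q^{-1}(G\pa_z\beta)\|_{L^2_z}\ls\|\beta\|_{L^2_z}\|G\|_{H^1_z}$. This controls the part of the $\cR$ norm that carries the weight $1/\rho$. The other part is controlled by \eqref{Sw} and \eqref{h}. Hence
\begin{equation}\label{S1}
\|Q^{-1}(\Sigma-\de^3\vartheta\sh'')\|_\cR\ls\ve_0A .
\end{equation}

{\bf Step 2.} The singular part of $W$.
Let $\mathcal O\phi=i(Y-c)\phi'-i\phi-\de^3(1+a)\phi'''$. Differentiating \eqref{h} three times gives the key identity
\[
i(Y-c)\sh'''-i\sh''-\alpha\de^3\pa_Y^5\sh=-4i\sh'' .
\]
Let $\zeta$ be a bump equal to $1$ for $|Y-Y_0|\le d/4$ and to $0$ for $|Y-Y_0|\ge d/2$. Let $\Pi$ be the projection on $m\de<1$. Define
\[
\widetilde W=\frac{\de^3}{4i}\zeta\vartheta\sh'',\qquad W_s=\Pi\widetilde W .
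\]
Then $|\pa_Y^j\widetilde W|\ls|\vartheta|\de^3\rho^{-3-j}$, and
\[
\mathcal O\widetilde W+\de^3\vartheta\sh''=G-\de^3\beta\widetilde W''',
\]
where $G$ is supported in $\rho\ge d/4$ and $|G|\ls|\vartheta|\de^3\rho^{-3}$. Thus $\|Q^{-1}G\|_\cR\ls\de^{-1/2}\|G\|\ls\|\vartheta\|$. By \eqref{sob},
\[
\de^3\|Q^{-1}(\beta\widetilde W''')\|_\cR\ls\de^{5/2}\big(\|\beta\widetilde W'''\|+\|\beta\widetilde W'''/\rho\|_{L^2_YL^1_z}\big)\ls\de^{5/2}\|\widetilde W'''\|\ls\|\vartheta\| .
\]
Since $Q^{-1}(1-\Pi)\le\de$ and $Q\Pi\le\de^{-1}$, Lemma \ref{lem:mult} also gives
\[
\|Q^{-1}\mathcal O(1-\Pi)\widetilde W\|+\de^3\|QW_s'\|+\|L_aW_s\|\ls\de^{3/2}\|\vartheta\| .
\]
Now $L_aW_s'-iW_s=\mathcal OW_s+\de^3Q^2W_s'$. With \eqref{emb} and \eqref{S1}, we conclude that
\begin{equation}\label{Ws}
\|Q^{-1}(L_aW_s'-iW_s+\Sigma)\|_\cR+\|L_aW_s\|_\cR+\sum_{j=0}^2\de^{j+1/2}\|\na^jW_s'\|\ls\ve_0A .
\end{equation}

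{\bf Step 3.} Conclusion.
By \eqref{EW}, $W_g=W-W_s$ and $p$ solve \eqref{C} for each $l$, with
\begin{align*}
Q\phi&=ig-\dv_h(f-B\na p)_h-(L_aW_s'-iW_s+\Sigma)+\de^3aW_g''',\\
\psi&=(f-B\na p)\cdot e_2-L_aW_s+\de^3aW_g'' .
\end{align*}
By \eqref{Ws} and Lemma \ref{lem:mult},
\[
\|\phi\|_\cF+\|\psi\|_\cF\ls A_0+\ve_0\big(\|\na p\|_\cF+\de^3\|Q^{-1}W_g'''\|_\cR+\de^{3/2}\|W_g''\|\big).
\]
Apply Proposition \ref{prop:C} and absorb the last three terms. We get $A\ls A_0$, together with the bounds of that proposition for $W_g'$. The bounds for $U$ now follow from \eqref{U}. Those for $\eta$ follow from $ik\eta=W_g'+W_s'+\dv_hU_h$.
\end{proof}

\section{Space-time estimates of the linearized system}

Let $b=(a,B)(t,Y,z)$ vanish for $t<T_0$, and assume that for $s,t\le T$
\begin{equation}\label{H}
\begin{gathered}
\|b(t)\|_{H^j}\le\ve_0\ell(t)^{3/2-j}\qquad(j=0,1,2),\\
\|b(t)-b(s)\|\le\ve_0\nu^{1/2}(1+\nu^{1/3}|t-s|).
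\end{gathered}
\end{equation}
Then $b(t)$ satisfies \eqref{b} for every $k\ne0$, with $\la=1/\ell(t)$ when $t\ge T_0$. We write $\cL\Psi=(f,g)$ for the system
\begin{equation}\label{lin}
\left\{\begin{aligned}
&(D-\nu\Delta-\nu a\pa_Y^2)U+({\rm Id}+B)\na p=f,\qquad \dv U=\pa_x\eta,\\
&(D-\nu\Delta-\nu a\pa_Y^2)\eta-U^2=g,\qquad (U,\eta)|_{Y=\pm1}=0 .
\end{aligned}\right.
\end{equation}
Solutions are taken with $U,\eta\in H^1_tL^2\cap L^2_tH^2$ and $\na p\in L^2_tL^2$. The field $U-\eta e_1$ solves a Stokes system with lower order terms and a small bounded perturbation of the coefficients. So \eqref{lin} is well posed in this class on bounded time intervals. We call $F=(f,\pa_xQ^{-1}g)$ the \emph{source}.

\subsection{Estimates with exponential weights}
Fix $k$. Put $\Gamma=\ga+\nu k^2$. Let $\ka=4\epsilon\Gamma$ if $k\ne0$, and $\ka=\nu$ if $k=0$. Define
\[
[\Psi]_\cI=\sup_\cI\|QU\|+\|n(\Psi)\|_{L^2(\cI)},\qquad \|F\|_\cE=\nu^{-1/2}\inf_{F=F_1+F_2}\big(\|F_1\|+\de\|\na F_2\|\big),
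\]
where $F_2=0$ if $k=0$.

\begin{Proposition}\label{prop:exp}
Let $\ve_0$ and $\epsilon$ be small. If $\Psi$ solves \eqref{lin} with zero data and $0\le\theta\le\ka$, then
\[
[e^{\theta t}\Psi]_{[0,T]}\ls\|e^{\theta t}F\|_{L^2(0,T;\cE)} .
\]
\end{Proposition}

\begin{proof}
For $k=0$ this is maximal regularity for the Stokes system and the heat equation, since $\|b\|_{L^\infty}\ls\ve_0$. By conjugation we may assume $k\ge1$.

{\bf Step 1.} Time-independent coefficients.
Let $b$ satisfy \eqref{b}, and let $0\le\theta\le\epsilon_1\ga$. Consider $\Psi$ such that $e^{\theta t}\Psi$ is in the above class on $\mathbb R$ and vanishes for $t\le0$. The Fourier transform in $t$ turns \eqref{lin} into \eqref{res}, with ${\rm Im}\,c=-\theta/k$ and with $(p,f)$ replaced by $(p/k,f/k)$. Proposition \ref{prop:res}, \eqref{emb} and Plancherel's theorem give
\begin{equation}\label{L2}
\ga^{1/2}\|e^{\theta t}Z\|_{L^2L^2}+\|e^{\theta t}n(\Psi)\|_{L^2}+k^{-1/2}\|e^{\theta t}(D-\nu\Delta)U\|_{L^2\cG}\ls\|e^{\theta t}F\|_{L^2\cE}.
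\end{equation}
With Lemma \ref{lem:sc}(a) for $\eta$, this is an a priori bound in our class, uniform along the path $sb$, $0\le s\le1$. For $s=0$, the operator linearized at the Couette flow generates an analytic semigroup and has compact resolvent. It has no eigenvalue with ${\rm Im}\,c\ge0$ by \cite{Rom}, and none with $-\epsilon_1\de\le{\rm Im}\,c\le0$ by Proposition \ref{prop:res}. So $\cL$ is onto for $s=0$, and hence for $s=1$ by the method of continuity. Thus \eqref{L2} holds for the solution of the initial value problem.

We next bound $\sup_t\|e^{\theta t}QU\|$. Fix $l$, let $A$ be the contribution of this mode to the left side of \eqref{L2}, and let $G=e^{\theta t}mU$. Then $\|G\|_{L^2L^2}\ls\nu^{-1/2}R^{-1}A$, and $DG=G_1+G_2$ with
\[
\|G_1\|_{L^2L^2}\ls\nu^{1/2}RA,\qquad \|\na G_2\|_{L^2L^2}\ls(km)^{1/2}A .
\]
We can take $G_2=0$ if $m\de\ge1$. After extension in $Y$, we can write $G_2=\int e^{i\xi Y}\phi_\xi(t)\,d\xi$ with $\int\|\phi_\xi\|_{L^2_t}d\xi\ls k^{1/2}A$. Plancherel's theorem in $Y$ gives
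\[
\Big\|\int_0^te^{-(ikY+\ga)(t-s)}\phi_\xi(s)\,ds\Big\|_{L^2(\mathbb R)}^2=\frac{2\pi}k\int_0^te^{-2\ga(t-s)}|\phi_\xi(s)|^2ds .
\]
Hence $\widetilde G=(D+\ga)^{-1}G_2$ satisfies $\|\widetilde G\|_{L^\infty L^2}+\ga^{1/2}\|\widetilde G\|_{L^2L^2}\ls A$. Moreover,
\[
\|G-\widetilde G\|_{L^\infty L^2}^2\le2\|G-\widetilde G\|_{L^2L^2}\|G_1+\ga\widetilde G\|_{L^2L^2}\ls A^2 .
\]

{\bf Step 2.} Freezing the coefficients.
We follow the method of \cite{CWZ}. Let $\theta\le\epsilon_1\ga/2$, $t_j=jT_0$ and $I_j=[t_j,t_{j+1})\cap[0,T]$. Let $\cL_j$ have the coefficients $b(t_j)$. Define $\Psi_j$ inductively, with zero data, by
\[
\cL_j\Psi_j=1_{I_j}\cL_j\Big(\Psi-\sum_{i<j}\Psi_i\Big).
\]
By uniqueness, $\Psi=\sum_{i\le j}\Psi_i$ up to time $t_{j+1}$. So on $I_j$ we have $\cL_j\Psi_j=(f,g)+\sum_{i\le j}(\cL_i-\cL)\Psi_i$.

For $t\in I_j$ let $\beta=b(t)-b(t_i)$ and $\ve=\ve_0(1+j-i)$. By \eqref{H} and interpolation,
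\[
\|\beta\|\ls\ve\nu^{1/2},\qquad \|\beta\|_{L^\infty_YL^2_z}\ls\ve\nu^{1/3}\le\ve k^{1/2}\de,\qquad \|\beta\|_{L^\infty_YH^1_z}\ls\ve .
\]
Use \eqref{sob} on the modes $m\de<1$ of a function $G$, and Lemma \ref{lem:mult} on the others. This gives
\[
\|\beta G\|\ls\ve\|QR^{-1}G\|,\qquad \|Q^{-1}(\beta G)\|\ls\ve\|R^{-1}G\| .
\]
Also $\|\beta G\|\le\|\beta\|\|G\|_{L^\infty}\ls\ve\nu^{1/2}k^{-1/2}\|Q^{1/2}\na G\|$. So the source of $(\cL_i-\cL)\Psi_i$ has $\cE$ norm $\ls\ve\,n(\Psi_i)$.

Let $A_j$ be the $L^2\cE$ norm of $e^{\theta t}$ times the source of $\cL_j\Psi_j$. Step 1 with the rate $\theta+\epsilon_1\ga/2$ gives $[e^{\theta t}\Psi_i]_{I_j}\ls e^{-\epsilon_1(j-i)}A_i$ for $j>i$. For $j=i$ we use the rate $\theta$. Therefore
\[
A_j\ls\|e^{\theta t}F\|_{L^2(I_j;\cE)}+\ve_0\sum_{i\le j}(1+j-i)e^{-\epsilon_1(j-i)}A_i .
\]
Young's inequality proves the proposition for $\theta\le\epsilon_1\ga/2$.

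Finally, multiplying $\Psi$ by $e^{\theta't}$ with $\theta'\le4\epsilon\nu k^2$ adds the source $\theta'(U,ikQ^{-1}\eta)$. Its $\cE$ norm is $\ls\epsilon\,n(\Psi)$, so it is absorbed.
\end{proof}

\subsection{Estimates with critical weights}

\begin{Proposition}\label{prop:lin}
Assume \eqref{H}. Let $\Psi$ solve \eqref{lin} with $U(0)=u_0\in H^1_{0,\sigma}$ and $\eta(0)=0$. Then
\[
E_2\ls\|u_0\|_{H^{1/2}_\sigma}+\nu^{-1/2}\lb M\|F\|_K\rb .
\]
\end{Proposition}

\begin{proof}
Let $M_k=M(1+|k|/K)$ and $\ka'=\nu/2+\epsilon\nu^{1/3}1_{k\ne0}$. For $k\neq0$ we have $M_k\approx\ell^{1/2}\big(1+(\nu k^2t)^{1/2}+(\ga t)^{3/2}\big)e^{\ka't}$. Hence, for all $k$ and $0<s\le t$,
\begin{equation}\label{M}
M_k(t)\ls\ell^{1/2}e^{\ka t/2},\qquad M_k(t)\ls(t/s)^{1/4}e^{\ka(t-s)/2}M_k(s).
\end{equation}
Moreover, $M_ke^{-\ka't}$ is comparable to a constant on each interval $[\tau/8,2\tau]$.

For $k=0$ we move the terms containing $b$ to the source and absorb them at the end. So for every $k$ we may assume that $b=0$ on $[0,2/\ga)$.

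{\bf Step 1.} Sources in $L^1L^2$.
Fix $k$, and let $A=\|F\|_{L^1L^2}$. Let $\Psi^\flat$ solve, with zero initial and boundary data,
\[
(D+\ga-\nu\Delta)U^\flat+\na p^\flat=f,\qquad (D+\ga-\nu\Delta)\eta^\flat=g,\qquad \dv U^\flat=ik\eta^\flat .
\]
The field $U^\flat+\na_hQ^{-2}(ik\eta^\flat)$ is solenoidal and vanishes on the walls. The energy inequality for this field and for $kQ^{-1}\eta^\flat$ shows that $G=(U^\flat,kQ^{-1}\eta^\flat)$ satisfies
\[
\|G\|_{L^\infty L^2}+\nu^{1/2}\|\na G\|_{L^2L^2}+\ga^{1/2}\|G\|_{L^2L^2}\ls A .
\]
The divergence condition also gives $\de\|\na kQ^{-1}(U^\flat\cdot e_2)\|\ls\ga\|G\|$.

Let $\Psi$ solve \eqref{lin} with zero data. Let $0\le\phi(t)\le1$ equal $1$ on the support of $F$. As long as $\phi b=0$, the difference $\Psi-\phi\Psi^\flat$ solves \eqref{lin} with right side
\[
(\ga\phi-\pa_t\phi)(U^\flat,\eta^\flat)+(0,\phi\,U^\flat\cdot e_2).
\]
The corresponding source has $L^2\cE$ norm
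\begin{equation}\label{flat}
\ls\big(\de^{-1}+\nu^{-1/2}\|\pa_t\phi\|_{L^2}\big)A .
\end{equation}

{\bf Step 2.} The case $u_0=0$.
Split $F$ into pieces supported in the intervals $\cI_s$, $s\in2^{\mathbb Z}$. For one such piece let $A_s=\nu^{-1/2}\|M_kF\|_{L^2L^2}$. We claim that, for $\tau\ge s$,
\begin{equation}\label{dy}
\sup_{\cI_\tau}M_kX_k+\|M_k\tX_k\|_{L^2(\cI_\tau)}\ls(s/\tau)^{1/4}A_s .
\end{equation}
Summation in $s$, and then in $k$, gives the proposition in this case. Note that $A\ls(\nu s)^{1/4}A_s$ when $\nu s\le1$.

We first bound $[M_k\Psi]_{\cI_\tau}$. If $s>\tau/8$, use Proposition \ref{prop:exp} with $\theta=\ka'$. If $s\le\tau/8$ and $\Gamma s\ge1/8$, use it with $\theta=\ka$. By \eqref{M} this gives the factor $(\tau/s)^{1/4}e^{-\ka\tau/4}\ls(s/\tau)^{1/4}$.

In the remaining case, $t_*=\min(\tau,\Gamma^{-1})\ge8s$. Take $\phi=1$ on $[0,t_*/2]$ and $\phi=0$ after $t_*$. Then \eqref{flat} is $\ls(\nu t_*)^{-1/2}A$. Proposition \ref{prop:exp} and \eqref{M} give
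\[
[M_k\Psi]_{\cI_\tau}\ls(\nu\tau)^{1/4}e^{-\ka\tau/2}(\nu t_*)^{-1/2}A\ls(\nu\tau)^{-1/4}A\ls(s/\tau)^{1/4}A_s .
\]

The factor $\Theta$ matters only for the modes $l$ with $R\ell(\tau)<1$. For these, $\tau<1/\ga$ and $\Gamma\tau\ls1$. So $M_k\approx\ell^{1/2}$ on $[0,2\tau]$, and the system is diagonal in $l$ there. Step 1 with $\phi=1$, applied to one mode, gives
\[
\|mU\|_{L^\infty L^2}+\nu^{1/2}\|\na mU\|_{L^2L^2}\ls RA\qquad\text{on }[0,2\tau].
\]
After multiplication by $\ell^{1/2}(R\ell)^{-1/4}$, the right side is $\ls(s/\tau)^{1/4}A_s$. Here $A$ and $A_s$ refer to this mode. This proves \eqref{dy}.

{\bf Step 3.} The initial data.
Fix $(k,l)\ne(0,0)$. A solenoidal field $v$ is determined by $v^2$ and $v^\perp=(lv^1-kv^3)/m$. Let $\cN_1$ be the fourth root of $(m^2-\pa_Y^2)^2$ with clamped boundary conditions. Let $\cN_2$ be the square root of $m^2-\pa_Y^2$ with Dirichlet conditions. Put $\cN=\cN_1\oplus\cN_2$ and $\xi=(\cN_1v^2/m,v^\perp)$. For $(k,l)=(0,0)$ we have $v^2=0$, and we use $\cN_2$ on $\xi=(v^1,v^3)$.

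Elliptic regularity and $[L^2,H^2_0]_{1/2}=H^1_0$ give, uniformly in $m$,
\[
\|\na^jv\|\ls\|\cN^j\xi\|,\qquad \|\na^jv^2\|\ls m\|\cN^{j-1}\xi\|\qquad(j=0,1,2).
\]
The first inequality is an equivalence for $j=0,1$. Let $\xi_0$ correspond to $u_0$. By interpolation, $\sum_{k,l}\|\cN^{1/2}\xi_0\|^2\ls\|u_0\|^2_{H^{1/2}_\sigma}$.

Let $\Lambda=\nu\cN^2+|k|\cN^{-1}$. Then $\Lambda\ge2\ka$ for small $\epsilon$. Let $v(t)$ correspond to $e^{-t\Lambda}\xi_0$, and set
\[
U^\sharp=e^{-ikYt}v(t),\qquad \eta^\sharp=-tU^\sharp\cdot e_2,\qquad p^\sharp=0 .
\]
This triple has the right initial values, boundary values and divergence. If $\cL\Psi^\sharp=(f^\sharp,g^\sharp)$, then $g^\sharp=-(tf^\sharp+2U^\sharp)\cdot e_2$.

Put $\tilde\xi=e^{-t\Lambda/4}\xi_0$. Since $|k|t\le t\Lambda\cN$, each factor $|k|t$ costs no more than $\cN$. Thus
\[
e^{\ka t}\|\na^j(U^\sharp,kQ^{-1}\eta^\sharp)\|\ls\|\cN^j\tilde\xi\|\qquad(j=0,1,2).
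\]
Write the source of $\Psi^\sharp$ as $F_1+F_2$. Here $F_2$ collects the terms coming from $|k|\cN^{-1}$ and from $-2U^\sharp\cdot e_2$. Then, using Lemma \ref{lem:mult} for the terms containing $a$,
\[
e^{\ka t}\|F_1\|\ls\nu\|\cN^2\tilde\xi\|,\qquad e^{\ka t}\|\na F_2\|\ls|k|\|\tilde\xi\|,
\]
where the norms now include the sum over $l$. The spectral theorem gives, for $\theta=1/4$ and $\theta=1/2$,
\begin{gather*}
\sup_t\ell^\theta\|\cN^{1/2+\theta}\tilde\xi\|+\nu^{1/2}\|\ell^\theta\cN^{3/2+\theta}\tilde\xi\|_{L^2L^2}\ls\|\cN^{1/2}\xi_0\|,\\
\|e^{\ka t}F_2\|_{L^2\cE}\ls\nu^{-1/2}\de|k|\,\|\Lambda^{-1/2}\xi_0\|\ls\de^{-1/2}\|\cN^{1/2}\xi_0\| .
\end{gather*}
Since $\ell^{1/2}\Theta m\le\ell^{1/2}\cN+\ell^{1/4}\cN^{3/4}$, the first line bounds the contribution of $\Psi^\sharp$ to $E_2$. By Step 2 it also bounds the response to $F_1$. The response to $F_2$ is bounded by Proposition \ref{prop:exp}, because $\ell/\de\le(\ga t)^{1/2}$ implies $M_k\Theta e^{-\ka t}\ls\de^{1/2}$.
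\end{proof}

\section{Nonlinear interactions}

In this section $\Psi$ solves \eqref{sys}, and $E_1$ is small.

\subsection{The coefficients}
Let $\|f\|_{H^j_\ell}=\sum_{i\le j}\ell^i\|\na^if\|$. On $\Omega$ we have
\begin{equation}\label{alg}
\|fg\|_{H^j_\ell}\ls\ell^{-3/2}\|f\|_{H^2_\ell}\|g\|_{H^j_\ell}\qquad(j\le2).
\end{equation}
By the Leibniz rule in $x$, the same holds for the norms $\|\cdot\|_{K,H^j_\ell}$. Let $\Phi$ be a smooth function of $\na\eta$ that vanishes at $0$. Then $\beta_k=\ell^{-3/2}\|\Phi_k\|_{H^2_\ell}$ satisfies $\|\beta\|_K\ls E_1e^{-\nu t/2}$, and $\|\Phi\|_{L^\infty}\ls E_1e^{-\nu t/2}$. The Sobolev inequalities on $I\times\T$ give
\begin{equation}\label{coef}
\frac{\|\Phi_k\|}{\ell^{3/2}}+\frac{\|\Phi_k\|_{L^\infty_YL^2_z}}{\ell}+\frac{\|\Phi_k\|_{L^\infty}}{\ell^{1/2}}+\|\na\Phi_k\|_{L^\infty_YL^2_z}+\|\na\Phi_k\|_{L^4}\ls\beta_k .
\end{equation}

\subsection{Estimate of $E_1$}

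\begin{Proposition}\label{prop:E1}
We have $E_1\ls\nu^{-1}E_2$ and $M\|D\na\eta\|\ls E_2$.
\end{Proposition}

\begin{proof}
Let $g_*=\nu(\Delta_\eta-\Delta)\eta$. On the walls, the equation for $\eta$ reduces to $\pa_Y^2\eta=0$. Using $\dv U=\pa_x\eta$, we find
\begin{align}
(D-\nu\Delta)\na\eta&=(\pa_xU^2,-\dv_hU_h,\pa_zU^2)+\na g_*,\label{e1}\\
(D-\nu\Delta)\Delta\eta&=\Delta_hU^2-\pa_Y\dv_hU_h-\pa_x\pa_Y\eta+\Delta g_* .\label{e2}
\end{align}
By \eqref{alg}, $M\|\na g_*\|_K\ls\nu E_1^2$ and $\nu^{-1/2}\lb M\|\Delta g_*\|_K\rb\ls E_1^2$.

The components of $\na\eta$ satisfy Dirichlet or Neumann conditions. For an $m$-accretive operator $\mathcal H$, \cite{Wei} gives $\|e^{-t\mathcal H}\|\le e^{\pi/2-t\psi}$, where $\psi=\inf\{\|(\mathcal H-is)v\|:s\in\mathbb R,\|v\|=1\}$. So, by Lemma \ref{lem:sc}(a), the semigroup in \eqref{e1} is bounded by $Ce^{-\ka t}$ for $k\ne0$. The same holds for $k=0$ by the Poincar\'e inequality, since $\pa_Y\eta$ has mean zero in $Y$. By \eqref{M},
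\[
M\|\na\eta\|_K\ls(E_2+\nu E_1^2)\int_0^t(t/s)^{1/4}e^{-\nu(t-s)/2}ds\ls\ell^2(\nu^{-1}E_2+E_1^2).
\]

Next let $(D-\nu\Delta)\theta=G$ for one mode $k$, with zero initial and Dirichlet data. We use Lemma \ref{lem:sc}(a), Plancherel's theorem and the inequality $\frac d{dt}\|\na\theta\|^2\le2\|D\theta\|\|\Delta\theta\|+2|k|\|\theta\|\|\theta'\|$. They give
\[
\|e^{\ka't}\na\theta\|_{L^\infty L^2}+\nu^{1/2}\|e^{\ka't}\theta\|_{L^2H^2}\ls\nu^{-1/2}\|e^{\ka't}G\|_{L^2L^2}.
\]
For $k=0$ this is the standard heat estimate. Apply it to \eqref{e2}, with a time cutoff that vanishes before $\tau/2$ and equals $1$ after $\tau$. The first three terms on the right of \eqref{e2} are bounded by $\|\na Z\|$. Hence
\[
\sup M\|\eta\|_{K,H^3}+\nu^{1/2}\lb M\|\eta\|_{K,H^4}\rb\ls\nu^{-1}E_2+E_1^2+\sup M\ell^{-1}\|\na^2\eta\|_K .
\]
Interpolate the last term between $\na\eta$ and $\na^3\eta$. We get $E_1\ls\nu^{-1}E_2+E_1^2$, which gives the first claim. The second follows from \eqref{e1}.
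\end{proof}

\subsection{Convolution estimates}
Put $\zeta_k=\langle k\rangle^{-1/2}\min(1,\langle k\rangle/K)^{1/12}$.

\begin{Lemma}\label{lem:conv}
Let $\alpha,\beta$ be nonnegative sequences with $\|\alpha\|_K=\|\beta\|_K=1$. Then
\begin{equation}\label{c1}
\|\beta*\alpha\|_K\ls(1+K)^{1/2},\qquad \|\beta*(\zeta\alpha)\|_K\ls1 .
\end{equation}
If $\alpha_0=0$, and if $\beta_0=0$ or $K\gtrsim1$, then
\begin{gather}
\|\beta*(|k|^{-\theta}\alpha)\|_K\ls K^{1/2-\theta}\qquad(\theta=0,\ 1/6),\label{c2}\\
\big\|1_{|k|>K}|k|^{-1/2}\big(\beta*(|k|^{1/3}\alpha)\big)\big\|_K\ls K^{1/3}.\label{c3}
\end{gather}
\end{Lemma}

\begin{proof}
We have $\|1_{k\ne0}|k|^\theta\alpha\|_{\ell^q}\ls K^{\theta+1/q-1/2}$ if $q=1$, $|\theta|<1/2$, or if $q=2$, $0\le\theta\le1$. Also $\|\zeta\alpha\|_{\ell^1}\ls1$ and $\|k\zeta\alpha\|_{\ell^2}\ls K(1+K)^{-1/2}$. Now \eqref{c1} and \eqref{c2} follow from
\[
\|\beta*\tilde\alpha\|_K\le\|\beta\|_K\|\tilde\alpha\|_{\ell^1}+K^{-1}\|\beta\|_{\ell^1}\|k\tilde\alpha\|_{\ell^2}.
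\]
The left side of \eqref{c3} is at most a constant times
\[
K^{-1}\big(\||k|^{1/2}\beta\|_{\ell^2}\||k|^{1/3}\alpha\|_{\ell^1}+\|\beta\|_{\ell^1}\||k|^{5/6}\alpha\|_{\ell^2}\big)\ls K^{1/3}.\qedhere
\]
\end{proof}

By \eqref{c1}, \eqref{coef} and $\ell(1+K)\le2$, multiplication by a smooth function of $\na\eta$ is bounded for $\|\cdot\|_K$ and for $\|\cdot\|_{K,L^2_YL^1_z}$. We omit such factors below.

\subsection{Estimate of $E_2$}
Define
\[
(a,B)=1_{t\ge T_0}P_0(a_*,B_*),\qquad (\tilde a,\widetilde B)=(a_*,B_*)-(a,B).
\]
Then \eqref{sys} takes the form \eqref{lin}, with
\[
f=N+\nu b_*\cdot\na_h\pa_YU+\nu\tilde a\pa_Y^2U-\widetilde B\na p,\qquad g=\nu b_*\cdot\na_h\pa_Y\eta+\nu\tilde a\pa_Y^2\eta .
\]
At each time, either $(\tilde a,\widetilde B)$ has zero mean in $x$, or $K\gtrsim1$. So \eqref{c2} and \eqref{c3} apply to these coefficients.

\begin{Proposition}\label{prop:src}
We have $\nu^{-1/2}\lb M\|F\|_K\rb\ls\nu^{-1}E_2^2+E_1E_2+\nu E_1^2$.
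\end{Proposition}

\begin{proof}
Write $X=\|X\|_K$ and $\tX=\|\tX\|_K$.

{\bf Step 1.} The term $N$.
By \eqref{K}, both $(\ell/\de)^3$ and $\langle k\rangle\ell$ are $\ls\langle k\rangle/K$. Hence $\sum_lm^{-2}\Theta^{-2}\ls\zeta_k^2$, and
\[
\|U_k\|_{L^2_YL^\infty_z}\ls\zeta_kX_k,\qquad \|\na U_k\|_{L^2_YL^\infty_z}\ls\nu^{-1/2}\zeta_k\tX_k .
\]
By interpolation, $\|U_k\|_{L^\infty}\ls\nu^{-1/4}\zeta_k(X_k\tX_k)^{1/2}$. Now \eqref{c1} and \eqref{coef} give
\[
\|\na^2\eta\,U\|_K\ls E_1X,\qquad \|\na^2\eta\,\na^2\eta\|_K\ls\ell^{-1/2}e^{-\nu t/2}E_1^2=M^{-1}E_1^2 .
\]
For the terms in \eqref{N} we therefore get
\[
\nu^{-1/2}M\|N\|_K\ls\nu^{-3/4}M^{-1}(MX+\nu E_1^2)(MX)^{1/2}(M\tX)^{1/2}+E_1M\tX .
\]
Since $\|M^{-1}\|_{L^4(\cI_\tau)}\ls\nu^{-1/4}$, the contribution of $N$ is $\ls\nu^{-1}E_2^2+E_1E_2$.

{\bf Step 2.} The other terms in $f$.
Directly from \eqref{c1} and \eqref{coef}, $\nu^{1/2}\|b_*\cdot\na_h\pa_YU\|_K\ls E_1\tX$. Write $\na p=\pi_1+\pi_2$ as in the definition of $n$. Then $\|\pi_{2,k}\|_{L^\infty}\ls\tX_k$, and $\pi_2$ has no zero mode. By \eqref{c2} and \eqref{K},
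\[
\nu^{-1/2}\|\widetilde B\pi_2\|_K\ls\nu^{-1/2}\ell^{3/2}K^{1/2}E_1\tX\le E_1\tX .
\]
Let $G$ be $\nu^{1/2}\pa_Y^2U$ or $\nu^{-1/2}\pi_1$, so that $\|QR^{-1}G_k\|\ls\tX_k$. The part of $G$ with $m\de\ge1$ has $K$-norm $\ls\tX$, and is treated by \eqref{c1}. The other part has no zero mode. By \eqref{sob}, its $k$-th mode has $L^2_YL^\infty_z$ norm $\ls\nu^{-1/3}|k|^{-1/6}\tX_k$. So, by \eqref{c2}, its product with $\tilde a$ or $\widetilde B$ has $K$-norm
\[
\ls\nu^{-1/3}\ell K^{1/3}E_1\tX\le E_1\tX .
\]
These terms contribute $E_1E_2$.

{\bf Step 3.} The term $g$.
The modes $0<|k|\le K$ occur only when $t\le T_0$. For them, \eqref{sob}, \eqref{c1} and \eqref{coef} give
\begin{align*}
\nu^{-1/2}M\|1_{|k|\le K}\pa_xQ^{-1}g\|_K&\ls\nu^{-1/2}MK^{1/2}\|g\|_{K,L^2_YL^1_z}\\
&\ls\nu^{1/2}K\ell^2E_1^2\ls\nu t^{-1/2}E_1^2 .
\end{align*}
This contributes $\nu E_1^2$.

For $|k|>K$, expand $\nu^{-1/2}\pa_xg$ by the Leibniz rule. Split $\pa_Y^2\pa_x\eta$ into its parts with $m\de<1$ and $m\de\ge1$. The second part equals $\dv_h$ of a field bounded in $L^2$ by $\|R^{-1}\na^2Z\|$. In this way $\nu^{-1/2}\pa_xg$ becomes a sum of terms of three types:
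\[
\dv_h(\Phi G),\qquad (\na\Phi)G,\qquad \tilde aG^{\rm lo}.
\]
Here $\Phi$ satisfies \eqref{coef}, $\|G_k\|\ls\tX_k$, and $\|G^{\rm lo}_k\|\ls\nu^{-1/3}|k|^{1/3}\tX_k$. The terms in which $\pa_x$ falls on a coefficient are of the second type, with $\Phi=\na\eta$ and $G=\nu^{1/2}\na\pa_x\eta$.

The first type is bounded by \eqref{c1}, since $Q^{-1}\dv_h$ is bounded. For the second type, \eqref{sob} gives a factor $|k|^{-1/2}\ls(1+K)^{-1/2}$, which cancels the constant in \eqref{c1}. For the third type, \eqref{sob} and \eqref{c3} give the factor $\nu^{-1/3}\ell K^{1/3}\le1$. Hence
\[
\nu^{-1/2}\|1_{|k|>K}\pa_xQ^{-1}g\|_K\ls E_1\tX ,
\]
and the proof is complete.
\end{proof}

\section{Global stability and long-time behavior}

\subsection{Global existence}
The Fujita--Kato solution is continuous in $H^{1/2}_\sigma$ and smooth at positive times \cite{FK,Soh}. It suffices to prove Theorem \ref{thm1} starting from a small positive time, and then to let that time tend to $0$. So we may assume that $u$ is smooth on $[0,T^*)$, where $T^*$ is the maximal time.

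Then $V\in C([0,T];H^4)\cap L^2(0,T;H^5)$ for $T<T^*$. The functionals $E_1(T)$ and $E_2(T)$ are continuous, and they tend to $0$ as $T\to0$. Suppose that
\[
E_1+\nu^{-1}E_2\le\ve_2
\]
on $[0,T]$, with $\ve_2$ small. Then $\|\na\eta\|_{L^\infty}\ls\ve_2$, so the coordinates remain valid.

The first condition in \eqref{H} follows from \S6.1. For $t\ge T_0$, Proposition \ref{prop:E1} gives
\[
\|\pa_t(a,B)\|=\|P_0D(a_*,B_*)\|\ls\ve_2\nu\ell^{-1/2}\ls\ve_2\nu^{5/6}.
\]
The jump of $(a,B)$ at $T_0$ is $O(\ve_2\nu^{1/2})$ in $L^2$. So the second condition in \eqref{H} holds too.

Propositions \ref{prop:lin}, \ref{prop:E1} and \ref{prop:src} now give \eqref{goal}. Hence
\begin{equation}\label{fin}
\nu E_1+E_2\ls\|u_0\|_{H^{1/2}_\sigma}.
\end{equation}
For $c_0$ small this improves the assumption. So \eqref{fin} holds for every $T<T^*$. By Step 1 in the proof of Proposition \ref{prop:src}, $\|U\|_{L^\infty}\ls\nu^{-1/4}(X\tX)^{1/2}$. Therefore $u=P^{-1}U-\eta e_1$ is bounded in $L^2_tL^\infty$ on bounded time intervals. Serrin's criterion gives $T^*=\infty$.

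\subsection{Global stability estimates}
Let $A=\|u_0\|_{H^{1/2}_\sigma}$. We have $\|w\|\ls A/M$ and $\|\eta\|\ls\nu^{-1}\ell^2A/M$. These give \eqref{m2}, and also \eqref{m3} for $t\le T_0$.

Now let $t\ge1/2$. We have $m/R\ge\nu^{1/3}$. So \eqref{sys}, \eqref{fin} and Proposition \ref{prop:src} give, in $L^2(t-1/4,t)$,
\[
\|\na^2U\|_K\ls\nu^{-5/6}A/M,\qquad \|DU\|_K\ls A/M .
\]
For each mode, $\big|\frac d{dt}\|\na U\|^2\big|+\|\na U\|^2\ls(\|DU\|+\|U\|)\|\Delta U\|$. Hence
\begin{equation}\label{gradU}
\|\na w(t)\|_K\ls\nu^{-5/12}A/M .
\end{equation}
For $t\ge T_0$, the old $x$-derivative is $\pa_x-J^{-1}\pa_x\eta\,\pa_Y$. By \eqref{coef} and the Poincar\'e inequality,
\[
\|u_{\neq}\|\ls\|\pa_xw\|+\|\pa_x\eta\|+\|\pa_x\eta\|_{L^\infty}\|\pa_Yw\|\ls K\big(\ell^{-1/2}+\nu^{-1}\ell^{3/2}+\nu^{-5/12}\big)A .
\]
Since $K\le(\nu^{1/3}t)^{-3/2}e^{-\epsilon\nu^{1/3}t}$, this proves \eqref{m3}.

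It remains to prove \eqref{m1}. We already know that $\|\eta\|_{W^{1,\infty}}\ls\nu^{-1}e^{-\nu t/2}A$. By \eqref{gradU} and the embedding $H^1(I\times\T)\subset L^q$, for every $q<\infty$ and $t\ge1/2$,
\[
\|w\|_{L^q}\le C_q(1+K)^{1/2}\|\na w\|_K\le C_q\nu^{-11/12}e^{-\nu t/2}A .
\]
Also $\|u\|_{H^1}\ls\nu^{-1}e^{-\nu t/2}A\ls c_0$. The standard smoothing estimate for strong solutions then gives $\|u(t)\|_{H^2}\ls\nu^{-C_1}e^{-\nu t/2}A$ for $t\ge1$, with an absolute constant $C_1$. Consequently $\|w\|_{C^{1/2}}\ls\nu^{-C_1-1}e^{-\nu t/2}A$. Interpolating with the $L^q$ bound, for $q$ large, we obtain $\|w\|_{L^\infty}\ls\nu^{-1}e^{-\nu t/2}A$. This proves \eqref{m1} and Theorem \ref{thm1}. \qed

\subsection{Proof of Theorem \ref{thm2}}
We return to the original coordinates, and allow constants to depend on $s$. Following Leray's classical argument, we find a time $t_0<1$ at which Theorem \ref{thm1} applies. Let $A=\nu^{s/2}\|u_0\|_{H^s_\sigma}\le c_s\nu^{5/4}$.

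Let $\Pi$ be the spectral projection on $\{\mathcal A\le\nu^{-1}\}$, and let $\mathbb P$ be the Leray projection. Put
\[
(\mathcal S_tq)(x,y,z)=(q^1+tq^2,q^2,q^3)(x-ty,y,z).
\]
For $|t|\le1$, $\mathcal S_t$ is bounded on $H^\theta_\sigma$ for $0\le\theta\le1$. Since $s<1/2$, $\mathbb P$ is bounded from $H^s$ to $H^s_\sigma$. Define $\tilde u=\mathcal S_tq(t)$, where $q$ solves the finite-dimensional linear equation
\[
\pa_tq=-2\Pi\mathcal S_{-t}\mathbb P(\tilde u^2e_1),\qquad q(0)=\Pi u_0 .
\]
On $[0,1]$ we have $\|q\|_{H^s_\sigma}\ls\|u_0\|_{H^s_\sigma}$. So $\|\tilde u\|_{H^\theta_\sigma}\ls\nu^{-\theta/2}A$ for $s\le\theta\le1$. Moreover,
\[
\mathbb P(\pa_t\tilde u+y\pa_x\tilde u+\tilde u^2e_1)=2\mathcal S_t(1-\Pi)\mathcal S_{-t}\mathbb P(\tilde u^2e_1).
\]
The right side has $L^2$ norm $\ls A$. Likewise $\|u_0-\tilde u(0)\|\ls A$.

The energy inequality for $u$ gives, in integrated form, the following inequality for $r=u-\tilde u$:
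\[
\frac d{dt}\|r\|^2+\nu\|\na r\|^2\ls\big(1+\nu^{-3}\|\na\tilde u\|^4\big)\|r\|^2+A^2+\nu\|\na\tilde u\|^2+\nu^{-1}\|\tilde u\|_{L^4}^4 .
\]
Here $\nu^{-3}\|\na\tilde u\|^4\ls\nu^{-5}A^4\ls1$, and $\nu^{-1}\|\tilde u\|_{L^4}^4\ls\nu^{-5/2}A^4\ls A^2$. By Gronwall's lemma,
\[
\sup_{[0,1]}\|r\|^2+\nu\int_0^1\|\na r\|^2dt\ls A^2 .
\]
So there is $t_0\in(0,1)$ from which the energy inequality holds and at which $\|\na r(t_0)\|\ls\nu^{-1/2}A$. By interpolation,
\[
\|u(t_0)\|_{H^{1/2}_\sigma}\ls\nu^{-1/4}A\le c_s\nu .
\]
If $c_s$ is small, Theorem \ref{thm1} applies to $u(t_0)$. By weak--strong uniqueness \cite{Soh}, $u$ coincides with the resulting solution for $t\ge t_0$. This proves Theorem \ref{thm2}. \qed

\end{document}
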